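# A positive minimal control time for the Schrödinger equation in an ellipsoid and on closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the free Schrödinger equation on a bounded domain or a closed manifold can be exactly controllable in large time but not in small time. This happens in the ellipsoid $x_1^2+x_2^2+2z^2<2$, for both internal and boundary control. It also happens, for suitable metrics, on every closed connected manifold of dimension at least three. In each case we compute the minimal time exactly.

## 1. Introduction

Let $M$ be a closed connected Riemannian manifold, or the closure of a smooth bounded Euclidean domain with positive principal curvatures. Let $\Delta$ be the Laplacian, with Dirichlet conditions if there is a boundary. For relatively open $\omega\subset M$, let $T_*(\omega)\in[0,\infty]$ be the infimum of the times $T$ such that
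$$\|u\|_{L^2(M)}^2\le C_T\int_0^T\|e^{it\Delta}u\|^2_{L^2(\omega)}\,dt\qquad\text{for all }u\in L^2(M).\tag{1}$$
For open $\Gamma\subset\partial M$, define $T_*(\Gamma)$ in the same way from
$$\|\nabla u\|_{L^2(M)}^2\le C_T\int_0^T\|\partial_ne^{it\Delta}u\|^2_{L^2(\Gamma)}\,dt\qquad\text{for all }u\in H^1_0(M).\tag{2}$$
By duality, these are the minimal times for exact controllability by internal controls (in $L^2$) and by Dirichlet boundary controls (in $H^{-1}$).

The equation has infinite speed of propagation, which leads to the following question.

> Does controllability in some time imply controllability in every time? That is, is $T_*$ always $0$ or $\infty$?

### Previous results

- Lebeau [14] proved that $T_*=0$ under the geometric control condition.
- Without that condition, $T_*=0$ for every nonempty open subset of a flat torus (Haraux, Jaffard, Komornik; see [2]) or of a negatively curved surface [10]. The same holds for open subsets of the disk that meet the boundary [1].
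- By Burq–Zworski [9] and Miller [16], $T_*(\omega)<\infty$ if and only if $\|u\|\le A\|(\Delta+\lambda)u\|+C\|u\|_{L^2(\omega)}$ uniformly in $\lambda$. If one can take $A=A(\lambda)\to0$, then $T_*=0$. Burq and Zhu [8] recently showed that any time set of positive measure then suffices. They point out the gap between the two conditions. In the cases they list where $A$ cannot tend to zero, one still has $T_*=0$.
- Positive finite minimal times are known for other operators: subelliptic ones (Burq–Sun [7], Fermanian Kammerer–Letrouit [11]; see also the lower bounds in [6]), and operators with confining potentials on $\mathbb R^d$ (see Prouff [17]).

To my knowledge, the question was open for the Laplacian of a smooth compact manifold or bounded domain. We answer it in the negative.

### New results

Let
$$\Omega=\{x_1^2+x_2^2+2z^2<2\}\subset\mathbb R^3,\qquad J(x_1,x_2,z)=(-x_2,x_1,-z).$$
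For $m\in\partial\Omega$, let $\gamma_m$ be the closed polygon with successive vertices $m,Jm,J^2m,J^3m$. For compact $K\subset\partial\Omega$, put
$$\omega_K=\overline\Omega\setminus\bigcup_{m\in K}\gamma_m,\qquad \Gamma_K=\partial\Omega\setminus\bigcup_{k=0}^3J^kK .$$

**Theorem 1.** *Let $K=\{m\in\partial\Omega:\ \frac12-\alpha\le z\le\frac12,\ 0\le\arg(x_1+ix_2)\le\alpha\}$. For all sufficiently small $\alpha>0$,*
$$T_*(\omega_K)=T_*(\Gamma_K)=\frac{5\alpha}8 .$$

Thus a control acting on the whole boundary except four small patches steers every state to every other, but only after a positive time.

**Theorem 2.** *Let $M$ be any closed connected smooth manifold of dimension $d\ge3$, and let $\tau>0$. There are a smooth metric on $M$ and an open set $\omega$ with $T_*(\omega)=\tau$. On $\mathbb T^3$, sets with $0<T_*<\infty$ exist for real-analytic metrics arbitrarily close to the flat one.*

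Both theorems come from a general formula. A *ray* is a unit-speed generalized geodesic. Let $\gamma$ be a periodic ray of length $\ell$ whose reflections, if any, are transversal. Let $\Pi$ be its Poincaré map at an interior unit covector $\rho_0$. Assume $d=\dim M\ge3$ and the following.

- **(H1)** The Poincaré section contains a two-dimensional symplectic submanifold $\mathcal O\ni\rho_0$ of fixed points of $\Pi$, with return time $\ell$.
- **(H2)** At each $o\in\mathcal O$, the map induced by $d\Pi$ on the symplectic normal space to $\mathcal O$ is symplectically conjugate to the time-one flow of $\frac12\theta(o)w(q)$. Here $\theta$ is smooth, and $w(q)=\sum_{k=1}^{d-2}\lambda_k|q_k|^2$ with $q_k\in\mathbb R^2$ and constants $\lambda_k>0$ of sum $1$.
- **(H3)** $d\theta(\rho_0)\ne0$, and $\theta_0=\theta(\rho_0)$ satisfies $\theta_0\sum n_k\lambda_k\notin2\pi\mathbb Z$ for integers with $1\le\sum|n_k|\le4$.

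For $d=3$, $\theta$ is the Floquet angle. We shrink $\mathcal O$ and regard its points as periodic rays. Define the *drift field* $X=\ell^{-1}H_\theta$ on $\mathcal O$, where $H_\theta$ is the Hamiltonian field of $\theta$.

Let $K^+$ be the set of rays in $\mathcal O$ that avoid $\omega$, and $K^-$ the set of those that avoid $\overline\omega$. Let $T^\pm(\omega)$ be the supremum of the durations of integral curves of $X$ contained in $K^\pm$, with $\sup\emptyset=0$. Let $N_\delta\subset M$ be the closed $\delta$-neighbourhood of $\gamma$.

**Theorem 3.** *There is $\delta>0$ such that every open $\omega\supset M\setminus N_\delta$ satisfies*
$$T^-(\omega)\le T_*(\omega)\le T^+(\omega)<\infty .$$
*In particular, $0<T_*(\omega)<\infty$ if also $\overline\omega\cap\gamma=\emptyset$.*

We make no claim about dimension two or about the endpoint $T=T_*$.

### The idea

The lower bound uses the method that Beschastnyi, Boscain and Sigalotti [5] applied to bilinear control. They place a localized WKB state where the control has no effect and absorb the remaining scalar term into a phase. Duhamel's formula and unitarity then turn a positive classical exit time into a positive quantum control time.

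To contradict (1), we need this at frequency $1/h\to\infty$, where packets travel at speed $2/h$. We therefore look for the exit time in the *space of periodic rays*. A packet with transverse energy $w$ moves across the family $\mathcal O$ by $w/2$ per revolution. The uncertainty principle gives $w\ge h$, and there are about $1/h$ revolutions per unit time. So the slowest packets drift at a finite, nonzero speed. Finiteness gives the lower bound, and nonvanishing gives the upper bound.

This mechanism is analogous to the guiding-centre drift in a magnetic field and to the quantized speeds in [7]. Effective dynamics on spaces of closed geodesics were studied by Macià and Rivière [15].

## 2. Standard tools

Write $P=\sqrt{-\Delta}$ and $p=|\xi|$, and let $\Phi_s$ be the broken Hamiltonian flow of $p$. We use the semiclassical Weyl calculus $c\mapsto c^{\mathrm w}$, on half-densities in the case of $M$, and semiclassical measures [18]. The class $S(1)$ consists of symbols bounded with all their derivatives. We also use three published facts.

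**(A) Egorov's theorem to second order** [13, §2]. A microlocally unitary Fourier integral operator whose principal symbol has constant argument conjugates $c^{\mathrm w}$ to $(c\circ\kappa)^{\mathrm w}+O(h^2)$, where $\kappa$ is its canonical map. Every local canonical map has such a quantization. Propagators of real, $h$-independent Weyl symbols have the same Egorov property.

**(B) The reflected wave group** [12]. Suppose a ray of length $s$ has interior endpoints and only transversal reflections. Microlocally near its initial covector, $e^{-isP}$ is a Fourier integral operator quantizing $\Phi_s$, modulo $O(h^\infty)$ in $L^2(M)$. Its principal symbol is the canonical half-density, times a Maslov factor and a factor $-1$ for each reflection. So (A) applies to it.

**(C) Geometric control for waves** (Bardos–Lebeau–Rauch [4]). If every ray meets an open set $\omega'$, then for some $L$,
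$$\|u\|^2\le C\int_0^L\|e^{-isP}u\|_{L^2(\omega')}^2\,ds.\tag{3}$$
We also use the localized boundary version, given by their lifting and propagation theorems. In a strictly convex domain there are no diffractive points. If every ray starting in $\overline{\omega'}$ meets the open set $\Gamma\subset\partial M$, then for some $L$,
$$\int_0^1\|e^{-isP}u\|^2_{L^2(\omega')}ds\le C\int_{-L}^L\|\partial_nP^{-1}e^{-isP}u\|^2_{L^2(\Gamma)}ds+C\|P^{-1}u\|^2.\tag{4}$$

## 3. Reduction to the wave group

A *high-frequency sequence* is a sequence of unit vectors $u_h$, with $h\to0$, spectrally supported in $\{|hP-1|\le\varepsilon_h\}$ for some $\varepsilon_h\to0$. Fix $T>0$ and $\omega\neq\emptyset$, and put
$$Q^H(u)=\int_0^T\|e^{-itH}u\|^2_{L^2(\omega)}\,dt .$$

**Lemma 4.**

*(a) For every high-frequency sequence, $Q^{P^2}(u_h)-Q^{2P/h}(u_h)\to0$.*

*(b) If no high-frequency sequence satisfies $Q^{P^2}(u_h)\to0$, then $T_*(\omega)\le T$.*

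*Proof.* Given $\varepsilon>0$, choose a real Schwartz function $\psi$ with $\|\psi-1_{[0,T]}\|_{L^1}\le\varepsilon$ and $\hat\psi$ supported in some $[-R,R]$. Fix an integer $N\ge\varepsilon^{-2}$, and cut the spectral axis of $P^2$ into intervals of length $2R$.

Given a unit vector $u$, delete its components in every $N$th interval, choosing the residue class so that the deleted part has norm at most $\varepsilon$. What remains is an orthogonal sum $\sum u_j$. The spectra of the $u_j$ lie in windows of length at most $2NR$, separated by $2R$. When $1_{[0,T]}$ is replaced by $\psi$, the cross terms between windows vanish. Hence, for $H=P^2$,
$$Q^H(u)=\sum_jQ^H(u_j)+O_T(\varepsilon).\tag{5}$$

(a) For eigenvalues $\lambda,\lambda'$ of $P$ occurring in $u_h$,
$$2(\lambda-\lambda')/h=(1+O(\varepsilon_h))(\lambda^2-\lambda'^2).$$
So (5) also holds for $H=2P/h$ when $h$ is small. On each window, $P^2-2P/h$ is a constant plus $O(NR\varepsilon_h)$. Let $h\to0$ and then $\varepsilon\to0$.

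(b) By hypothesis there is $c>0$ such that $Q^{P^2}(u)\ge c\|u\|^2$ whenever $u$ has spectrum in $\{|hP-1|\le c\}$ for some $h\le c$. Taking $\varepsilon$ small in (5) gives $Q^{P^2}(u)\ge\frac c2\|u\|^2$ on a subspace of finite codimension. Thus, for every $T'\ge T$, the nonnegative operator defined by the integral in (1) over $[0,T']$ is Fredholm.

Its kernel $\mathcal Z_{T'}$ is finite-dimensional and decreases with $T'$. Given $T'>T$, there are therefore $T\le T_1<T_2\le T'$ with $\mathcal Z_{T_1}=\mathcal Z_{T_2}$. This space is invariant under $e^{is\Delta}$ for small $s\ge0$. If it were nonzero, it would contain an eigenfunction vanishing on $\omega$, contradicting unique continuation. So $\mathcal Z_{T'}=0$, and (1) holds in time $T'$. ∎

## 4. A normal form for one revolution

Move $\rho_0$ along $\gamma$ so that its base point is not a self-intersection. Fix a small open ball $D$ around that point, such that the ball of twice the radius is interior and meets $\gamma$ in a single diameter. The chart constructed below lies over $D$. All choices in this section are made before $\delta$.

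**Lemma 5.** *There are symplectic coordinates $(q,\zeta)$ centred at $\rho_0$, with $\zeta=(y,\eta,y',\eta')$, having the following properties.*

1. *The rays of $\mathcal O$ are the lines $\{q=0,\ \eta'=0,\ (y,\eta)=\mathrm{const}\}$, and $X=\ell^{-1}\partial_y$.*
2. *Near $0$ we have $\Phi_\ell=\kappa_0\circ\kappa_1$, where $\kappa_0$ is the time-one flow of $\frac12(\theta_0+\eta)w(q)$.*
3. *The map $\kappa_1$ is the time-one flow of a compactly supported time-dependent Hamiltonian*
$$a_\sigma=\beta_\sigma(q,\zeta)+O(|q|^5),\tag{6}$$
*where $\beta_\sigma$ is a quadratic form in $|q_1|^2,\dots,|q_{d-2}|^2$ with coefficients smooth in $\zeta$.*

*Proof.* Let $\Sigma$ be the manifold swept out near $\rho_0$ by $\mathcal O$ under the flow and the dilations in $\xi$. It is four-dimensional, symplectic, and fixed pointwise by $\Phi_\ell$. Extend $\theta$ invariantly to $\Sigma$.

On $\Sigma$, the functions $\eta=\theta-\theta_0$ and $\eta'=p-1$ are independent and Poisson commute. Complete them to Darboux coordinates $\zeta$ on $\Sigma$, and then to Darboux coordinates $(q,\zeta)$ with $\Sigma=\{q=0\}$. This gives property 1. All later changes of coordinates fix $\Sigma$ pointwise.

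By (H3), the normal eigenvalues are simple, so the conjugation in (H2) can be chosen smooth in $\zeta$. It is realized by a constant linear change in $q$, followed by the time-one flow of a $\zeta$-dependent quadratic form in $q$. After this, $\kappa_1=\kappa_0^{-1}\Phi_\ell$ is tangent to the identity along $\Sigma$. It therefore has a generating function $x\cdot\xi+f$ with $f=O(|q|^3)$.

Now apply Birkhoff's procedure in degrees $k=3$ and then $k=4$. Conjugating $\Phi_\ell$ by the flow of a function $g(q,\zeta)$, homogeneous of degree $k$ in $q$, changes $f$ by
$$\pm\big(g(R_\zeta q,\zeta)-g(q,\zeta)\big)+O(|q|^{k+1}).$$
Here $R_\zeta$ rotates $q_j$ through the angle $\lambda_j\theta$. In complex coordinates, (H3) lets us remove every monomial except the products $|q_i|^2|q_j|^2$. So $f$ has the form (6).

The generating functions $x\cdot\xi+\sigma f$ give an isotopy from the identity to $\kappa_1$, with Hamiltonian $\pm f+O(|q|^6)$. Multiply this Hamiltonian by cutoffs in $q$ and in $\zeta$. ∎

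On $L^2(\mathbb R^d)$, let $\hat w=w^{\mathrm w}$. This is a harmonic oscillator in the $q$ variables, with lowest eigenvalue $h$. Put
$$W=e^{-i\ell P},\qquad U_0=\exp\Big(-\frac i{2h}(\theta_0+hD_y)\hat w\Big).$$
On the eigenspace $\hat w=E$, the operator $U_0$ is translation by $E/2$ in $y$, times a phase.

Let $F:L^2(M)\to L^2(\mathbb R^d)$ be a compactly microlocalized quantization of the chart, as in (A), unitary microlocally near $\rho_0$. Then $F^*c^{\mathrm w}F$ has principal symbol $\tilde\chi c$, where $\tilde\chi\ge0$ is supported in the chart and equals $1$ near $0$.

**Lemma 6.** *There are a neighbourhood $\mathcal N$ of $0$, a real number $\phi(h)$ and a unitary operator $U=U_0U_1$ such that, for $c\in C_c^\infty(\mathcal N)$,*
$$c^{\mathrm w}(FW-e^{i\phi}UF)=O(h^\infty),\qquad (WF^*-e^{i\phi}F^*U)c^{\mathrm w}=O(h^\infty).\tag{7}$$
*Here $U_1=V(1)$, where*
$$ih\partial_\sigma V=A_\sigma V,\qquad V(0)=I,\qquad A_\sigma=(a_\sigma+h^2r_\sigma)^{\mathrm w}.$$
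*The symbols $a_\sigma,r_\sigma$ are real, bounded in $C_c^\infty$ and piecewise smooth in $\sigma$, and $a_\sigma$ has the form (6).*

*Proof.* Let $V_0$ be the time-one propagator of the Hamiltonian in Lemma 5. By (B), the operator $(U_0V_0)^{-1}FWF^*$ quantizes the identity near $0$. So it is a constant phase times a microlocally unitary pseudodifferential operator, with principal symbol $e_0$, say.

By (A), it commutes with each $c^{\mathrm w}$ up to $O(h^2)$. Hence $\{e_0,c\}=0$ for all $c$, and $e_0$ is constant. Taking a logarithm, the operator equals $e^{i\phi}\exp(-ihr^{\mathrm w})$ microlocally, with $r$ real. Set $U_1=V_0\exp(-ihr^{\mathrm w})$ and concatenate the two evolutions. ∎

We take $\mathcal N$ so small that $F$ is microlocally unitary there. Fix a cube $B\subset\mathbb R^4$ centred at $0$, and $\chi\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ near $0$, such that
$$\{w\in\operatorname{supp}\chi\}\times\overline B\subset\mathcal N.$$

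The rays of $\mathcal O$ contained in $N_\delta$ shrink to $\gamma$ as $\delta\to0$. So for small $\delta$, the set $K^+$ is compact and lies well inside the $(y,\eta)$-face of $B$. In particular, $T^+<\infty$.

## 5. The lower bound in Theorem 3

Let $g_\zeta$ be the normalized standard Gaussian coherent state centred at $(0,\zeta)$. Then $\hat wg_\zeta=hg_\zeta$.

A symbol vanishing to order $k$ at $(0,\zeta)$ maps $g_\zeta$ to $O(h^{k/2})$. Also, $g_\zeta$ is an eigenfunction of $\beta_\sigma(\cdot,\zeta)^{\mathrm w}$, with a real eigenvalue proportional to $h^2$. Therefore
$$A_\sigma g_\zeta=h^2e_\sigma(\zeta)g_\zeta+O(h^{5/2}),\qquad e_\sigma(\zeta)\in\mathbb R .$$
As in [5], we absorb the scalar term into a phase. Duhamel's formula gives
$$U_1g_\zeta=e^{-ih\int_0^1e_\sigma d\sigma}g_\zeta+O(h^{3/2}).$$
Since $U_0$ translates $g_\zeta$ by $h/2$, relation (7) gives, uniformly for $\zeta\in B$,
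$$WF^*g_\zeta=e^{i\phi'}F^*g_{\zeta+(h/2,0,0,0)}+O(h^{3/2}),\qquad\phi'\in\mathbb R.\tag{8}$$

Let $0<T<T^-$. Choose $(y_0,\eta_0)$ with $(y_0+t/\ell,\eta_0)\in K^-$ for $0\le t\le T$. Put $\zeta_j=(y_0+jh/2,\eta_0,0,0)$ and $\psi_j=F^*g_{\zeta_j}$. Since $W$ is unitary, the errors in (8) simply add:
$$W^j\psi_0=e^{i\phi_j}\psi_j+O(h^{1/2}),\qquad 0\le j\le\frac{2T}{h\ell}.$$

By (B) and unitarity, the mass of $e^{-isP}\psi_j$ concentrates at the base point of $\Phi_s(0,\zeta_j)$. This is uniform in $j$ and in $s\in[0,\ell]$ at distance at least $\varepsilon$ from the reflection times. These base points stay at a positive distance from $\overline\omega$. Hence
$$\int_0^\ell\|e^{-isP}\psi_j\|^2_{L^2(\omega)}ds\to0\quad\text{uniformly in }j,$$
and so
$$Q^{2P/h}(\psi_0)\le\frac h2\sum_{0\le j\le 2T/(h\ell)}\int_0^\ell\|e^{-isP}W^j\psi_0\|^2_{L^2(\omega)}ds\longrightarrow0 .$$

Finally, $\|\psi_0\|\to1$ and $\|(h^2P^2-1)\psi_0\|\to0$. So $\psi_0$ differs by $o(1)$ from a high-frequency sequence $u_h$. By Lemma 4(a), $Q^{P^2}(u_h)\to0$, and (1) fails in time $T$. ∎

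## 6. The upper bound in Theorem 3

We must show that no solution drifts more slowly than these packets.

### 6.1 A commutator estimate

For $b\in C_c^\infty(B)$, the operator $b^{\mathrm w}$ acts in the $\zeta$ variables and commutes with $\hat w$. Put
$$G_b=\chi(\hat w)\,b^{\mathrm w}\,\hat w^{-1},\qquad \Lambda=\hat w^{1/2}.$$
Dividing by $\hat w$ lets us treat all transverse energies at once.

**Lemma 7.** *Uniformly in $h$, and for $b$ in bounded subsets of $C_c^\infty(B)$,*
$$\big\|\big(U^*G_bU-G_b-\tfrac12(\partial_yb)^{\mathrm w}\big)v\big\|\le C\|\Lambda v\| .$$

*Proof.* Write $R\in\mathcal S_m$ if $\Lambda^kR\Lambda^{-k-m}$ is bounded uniformly in $h$ for each $k\in\mathbb Z$. Then $\mathcal S_m\mathcal S_{m'}\subset\mathcal S_{m+m'}$. Let $\hat q$ denote the quantized components of $q$; they belong to $\mathcal S_1$. For $k\ge0$,
$$\|\Lambda^kv\|\asymp\sum_{|n|\le k}h^{(k-|n|)/2}\|\hat q^{\,n}v\| .$$
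We claim that
$$c\in S(1),\quad c=O(|q|^l)\quad\Longrightarrow\quad h^jc^{\mathrm w}\in\mathcal S_m\quad\text{for }0\le m\le l+2j.\tag{9}$$
For $l=j=0$, use the norm equivalence, the relation $[\hat q,c^{\mathrm w}]\in hS(1)^{\mathrm w}$, and duality. Powers of $h$ are handled by $h\le\Lambda^2$. The general case follows by induction on $l$. Indeed, $c$ is a sum of terms $q_*\tilde c$, with $q_*$ a component of $q$ and $\tilde c=O(|q|^{l-1})$ in $S(1)$, and
$$(q_*\tilde c)^{\mathrm w}=\tilde c^{\,\mathrm w}\hat q_*\pm\tfrac{ih}2\{q_*,\tilde c\}^{\mathrm w}.$$

Write $\mathcal D=\frac ih[A_\sigma,\cdot\,]$. We apply (9) three times.

- Since $w$ is quadratic, $\mathcal D\hat w=\{a_\sigma+h^2r_\sigma,w\}^{\mathrm w}$ exactly. As $\{\beta_\sigma,w\}=0$, this symbol is $O(|q|^5)+h^2O(|q|)$. So $\mathcal D\hat w\in\mathcal S_2\cap\mathcal S_5$, and $\mathcal D(\hat w^{-1})=-\hat w^{-1}(\mathcal D\hat w)\hat w^{-1}\in\mathcal S_1$.
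- The symbol of $\mathcal Db^{\mathrm w}$ lies in $\{a_\sigma,b\}+h^2S(1)$, and $\{a_\sigma,b\}=O(|q|^4)$. So $\mathcal Db^{\mathrm w}\in\mathcal S_1\cap\mathcal S_3$. The same holds with $\partial_yb$ in place of $b$.
- The symbol of $\mathcal D\chi(\hat w)$ lies in $S(1)$ and is $O(h^\infty)$ near $q=0$. So $\mathcal D\chi(\hat w)\in\mathcal S_3$.

Put $G'=G_b+\frac12(\partial_yb)^{\mathrm w}$. By the Leibniz rule, $\mathcal DG'\in\mathcal S_1$. Since $\mathcal D\hat w\in\mathcal S_2$, Gronwall's lemma gives $\|\Lambda V(\sigma)v\|\le C\|\Lambda v\|$. Hence
$$\|(U_1^*G'U_1-G')v\|\le\int_0^1\|(\mathcal DG')V(\sigma)v\|\,d\sigma\le C\|\Lambda v\|.\tag{10}$$

On the eigenspace $\hat w=E$, the operator $U_0^*G_bU_0-G'$ has symbol
$$\chi(E)\frac{b(y+E/2,\cdot)-b(y,\cdot)}E-\frac12\partial_yb .$$
This is $O(\min(E,1))$ in $S(1)$, so $\|(U_0^*G_bU_0-G')v\|\le C\|\Lambda v\|$. Apply this bound to $U_1v$ and combine it with (10). ∎

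### 6.2 Rays trapped in the tube

**Lemma 8.** *The following hold for small $\delta$.*

*(a) Every ray contained in $N_\delta$ meets $D$.*

*(b) Let $S$ be a set of interior unit covectors over $N_\delta$, invariant under the flow along segments with interior endpoints and only transversal reflections. Then every point of $S$ over $\overline D$ lies on a ray of $\mathcal O$ or on its reversal. That ray is $o(1)$-close to $\gamma$ as $\delta\to0$.*

*Proof.* (a) Otherwise, letting $\delta\to0$ gives a limit ray contained in the trace of $\gamma$ and avoiding $D$. But such a ray contains a segment of $\gamma$, so it is $\gamma$ or its reversal.

(b) For a point of $S$ over $\overline D$, a geodesic segment of fixed length through it stays in $N_\delta$. So the point is $o(1)$-close in phase space to $\gamma$ or its reversal. By symmetry, assume the former.

Flow the point to the section $\{y'=0,\ p=1\}$. Its next return lies in $S$ and over $D$, so the same bound makes that return $o(1)$-close to $\rho_0$. By induction, all returns exist and stay $o(1)$-close to $\rho_0$.

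Let $y_j,w_j$ be the values of $y,w$ at the $j$th return. By Lemma 5, $\Phi_\ell$ changes $y'$ by $O(w^2)$, so the return time is $\ell+O(w^2)$. Therefore
$$y_{j+1}=y_j+\tfrac12w_j+O(w_j^2),\qquad w_{j+1}=w_j+O(w_j^2).$$
Since $y_j$ is bounded, $\sum w_j<\infty$. Then $w_j\ge w_0\prod_i(1-Cw_i)$, and the product is positive. As $w_j\to0$, this forces $w_0=0$. ∎

### 6.3 Proof that $T_*\le T^+$

Let $T>T^+$. By Lemma 4, it suffices to rule out a high-frequency sequence for which $u(t)=e^{-2itP/h}u_h$ satisfies
$$\int_0^T\|u(t)\|_{L^2(\omega)}^2dt\to0.$$
Suppose that such a sequence exists.

**Step 1: concentration on the family.** Pass to a subsequence for which $u$ has a semiclassical measure $\mu$ on $(0,T)\times T^*M^\circ$. Let $S$ be the projection of its support to $T^*M^\circ$. Then $S\subset\{p=1\}$, and $S$ lies over $M\setminus\omega\subset N_\delta$.

Since $e^{-isP}u(t)=u(t+hs/2)$, fact (B) gives the invariance required in Lemma 8(b). So inside the chart, $S$ is contained in $\{q=0,\ (y,\eta)\in K^+\}$. In particular, $v(t)=Fu(t)$ satisfies
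$$\int_0^T\|\Lambda v(t)\|^2dt\longrightarrow\int\tilde\chi\,w\,d\mu=0.\tag{11}$$

**Step 2: a transport equation.** Put $Z=h\chi(\hat w)\hat w^{-1}$. Since $\hat w\ge h$, we have $0\le Z\le1$. Along a further subsequence, define measures on $(0,T)\times B$ by
$$\int b\,d\mu_0=\lim\int\langle b(t)^{\mathrm w}v,v\rangle dt,\qquad \int b\,d\nu=\lim\int\langle Zb(t)^{\mathrm w}v,v\rangle dt .$$
The operator $Z$ commutes with $b^{\mathrm w}$, so Gårding's inequality gives
$$0\le\nu\le\mu_0 .$$
The measure $\mu_0$ is the projection of $\tilde\chi\mu$, so it is supported in $\{(y,\eta)\in K^+\}$.

Let $b\in C_c^\infty((0,T)\times B)$ and $\tau_h=h\ell/2$. Since $u(t+\tau_h)=Wu(t)$, relation (7), Lemma 7 and (11) give
$$\int\Big(\langle G_{b(t)}v(t+\tau_h),v(t+\tau_h)\rangle-\langle G_{b(t)}v(t),v(t)\rangle\Big)dt\longrightarrow\frac12\int\partial_yb\,d\mu_0 .$$
We may use (7) because $G_b=O(h^{-1})$ is microlocalized in $\mathcal N$.

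After a change of variable, the left side equals
$$\int\langle G_{b(t-\tau_h)-b(t)}v,v\rangle dt=-\frac\ell2\int\langle Z(\partial_tb)^{\mathrm w}v,v\rangle dt+O(h).$$
Put $Y=\ell y$, so that $X=\partial_Y$. We obtain
$$\int\partial_tb\,d\nu+\int\partial_Yb\,d\mu_0=0.\tag{12}$$

**Step 3: $\mu_0=0$.** Suppose that $(t_0,\zeta_0)\in\operatorname{supp}\mu_0$, and let $(Y_0,\eta_0)\in K^+$ be the corresponding ray. Since $T>T^+$, there are $Y_-<Y_0<Y_+$ within the range of $B$ such that
$$Y_+-Y_-<T,\qquad (Y_\pm,\eta_0)\notin K^+.$$
Either $t_0>Y_0-Y_-$ or $T-t_0>Y_+-Y_0$. Equation (12) is symmetric under $(t,Y)\mapsto(T-t,-Y)$, so we may assume the first.

For small $\varepsilon>0$, choose smooth nonnegative functions as follows.

- $f_0(\eta,y',\eta')$ is positive at $\zeta_0$. Its support is so small that $f_0\mu_0=0$ on $\{|Y-Y_-|\le\varepsilon\}$.
- $f_1$ is compactly supported in $(Y_--\varepsilon,Y_+)$, with $f_1'\le0$ on $[Y_-,\infty)$ and $f_1'(Y_0)<0$.
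- $f_2$ is nondecreasing, vanishes on $(-\infty,2\varepsilon-Y_-]$, and is positive at $t_0-Y_0$.
- $f_3$ is nonincreasing, vanishes near $T$, and is positive at $t_0$.

Then $b=f_0\,f_1(Y)f_2(t-Y)f_3(t)$ is compactly supported in $(0,T)\times B$, and (12) reads
$$\int f_0f_1'f_2f_3\,d\mu_0-\int f_0f_1f_2'f_3\,d(\mu_0-\nu)+\int f_0f_1f_2f_3'\,d\nu=0 .$$
Each of the three terms, with its sign, is nonpositive. The first is strictly negative. This contradiction shows that $\mu_0=0$.

**Step 4: conclusion.** We have shown that $\mu$ vanishes in a neighbourhood of $\rho_0$ that does not depend on $\delta$. The reversed ray satisfies (H1)–(H3), with $X$ replaced by $-X$ and the same $T^+$. So $\mu$ also vanishes near $-\rho_0$.

By Lemma 8(b) and invariance, $S$ has no point over $\overline D$ when $\delta$ is small. Hence
$$\int_0^T\|u(t)\|^2_{L^2(\omega\cup D)}dt\to0.$$
But every ray meets $\omega\cup D$, by Lemma 8(a). Summing (3) over consecutive subintervals of $[0,2T/h]$ bounds this integral below by a positive constant. This contradiction proves Theorem 3. ∎

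## 7. The ellipsoid: proof of Theorem 1

### 7.1 The periodic family

Highly degenerate families of periodic orbits in spheroids are known in nuclear physics [3]. We compute what we need directly.

Let $\mathcal E=x_1^2+x_2^2+2z^2$. For $m\in\partial\Omega$,
$$|Jm-m|^2=2\mathcal E(m)=4,\qquad 2m-Jm-J^{-1}m=\nabla\mathcal E(m).\tag{13}$$
So every $\gamma_m$ is a billiard trajectory of length $\ell=8$.

On this family the canonical one-form is $\frac12(Jm-m)\cdot dm$. Its differential is
$$dx_1\wedge dx_2=d(1-z^2)\wedge d\varphi,\qquad\varphi=\arg(x_1+ix_2).\tag{14}$$
Thus (H1) holds for $0<z<1$.

To find the Floquet angle, rotate so that $m=(r,0,z)$, with $r^2=2(1-z^2)$. Billiard orbits are critical points of $\sum|m_{j+1}-m_j|$ subject to $\mathcal E(m_j)=2$. By (13), the Lagrange multiplier is $\frac12$. Twice the second variation, on tangent vectors $v_j$, is therefore
$$\sum_j\Big(|v_{j+1}-v_j|^2-|J^je\cdot(v_{j+1}-v_j)|^2-|(J-1)v_j|^2\Big),\qquad e=\tfrac12(-r,r,-2z).$$
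Its Euler–Lagrange equation is the linearized billiard equation.

Insert $v_j=e^{ij\vartheta}J^jv$, where $v=(2za,\,b,\,-ra)$ is a general complex tangent vector at $m$. We have
$$\langle Jv,v\rangle=-r^2|a|^2+4iz\operatorname{Im}(a\bar b),\qquad e\cdot v=e\cdot Jv=rb/2 .$$
Each summand therefore equals
$$-(1-\cos\vartheta)\,r^2\big(2|a|^2+\tfrac12|b|^2\big)+8z\sin\vartheta\,\operatorname{Im}(a\bar b).$$
The sequence $v_j$ solves the linearized equation exactly when $v$ lies in the kernel of this Hermitian form. The determinant of the form is
$$(1-\cos\vartheta)^2r^4-16z^2\sin^2\vartheta .$$
It vanishes when $\tan(\vartheta/2)=2z/(1-z^2)$, that is, for $\vartheta=4\arctan z$.

So the linearization of $J^{-1}\circ(\text{billiard map})$ has eigenvalues $1,1,e^{\pm4i\arctan z}$. The Poincaré map is the fourth power of this map. Hence (H2) holds with
$$\theta=\pm16\arctan z .$$
Since $e^{2i\arctan(1/2)}=(3+4i)/5$ is not a root of unity, (H3) holds at $z=\frac12$. By (14),
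$$X=\pm\frac{1}{z(1+z^2)}\,\partial_\varphi.\tag{15}$$

### 7.2 Internal control

Let $m_0$ be the boundary point with $z=\frac12$ and $\varphi=0$, and take $\gamma=\gamma_{m_0}$. Let
$$K=\{z_1\le z\le z_2,\ \varphi_1\le\varphi\le\varphi_2\}$$
be any nondegenerate rectangle sufficiently close to $m_0$. Then Theorem 3 applies to $\omega_K$. Chords meet $\partial\Omega$ only at their endpoints, so $K^+=K$.

Consider the map $(m,s)\mapsto(1-s)m+sJm$. In the tangent basis used above, its Jacobian is
$$-4z^2\big((1-s)^2+s^2\big)-r^2(1-2s)^2\ne0\qquad(0\le s\le1).$$
It is thus a local diffeomorphism into $\overline\Omega$, up to the boundary. So for $m\in\operatorname{int}K$, the ray $\gamma_m$ avoids $\overline{\omega_K}$. That is, $K^-\supset\operatorname{int}K$.

By (15) and Theorem 3,
$$T^-(\omega_K)=T_*(\omega_K)=T^+(\omega_K)=(\varphi_2-\varphi_1)\,z_2(1+z_2^2).\tag{16}$$
For the rectangle in Theorem 1, this equals $5\alpha/8$.

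### 7.3 Boundary control

Let $K$ be as in Theorem 1, and write $\Gamma=\Gamma_K$. For a Dirichlet Schrödinger solution $v$, a smooth vector field $\mathbf b$ and an interval $I$, the Rellich multiplier identity gives
$$\Big|\int_I\!\int_{\partial\Omega}(\mathbf b\cdot n)|\partial_nv|^2\Big|\le C\int_I\|v\|^2_{H^1(\operatorname{supp}\mathbf b)}dt+C\|v(0)\|\,\|\nabla v(0)\|.\tag{17}$$

**Lower bound.** Let $T<5\alpha/8$. By (16), there is a rectangle $K'\subset\operatorname{int}K$ with $T^-(\omega_{K'})>T$. Since $\overline\Gamma\subset\omega_{K'}$, we can choose $\mathbf b$ compactly supported in $\omega_{K'}$ with $\mathbf b\cdot n\ge1_\Gamma$.

Take the sequence $u_h$ of Section 5 for $\omega_{K'}$, and put $v=he^{it\Delta}u_h$. Then $\|v\|=h$ and $\|\nabla v\|\to1$. Integration by parts with a cutoff gives
$$\|v\|^2_{H^1(\operatorname{supp}\mathbf b)}\le C\|v\|_{L^2(\omega_{K'})}\big(\|\Delta v\|+\|v\|_{H^1}\big)\le C\|e^{it\Delta}u_h\|_{L^2(\omega_{K'})}.$$
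By (17), $\int_0^T\|\partial_nv\|^2_{L^2(\Gamma)}dt\to0$. So (2) fails in time $T$.

**Upper bound.** Put $\mathcal C=1_\Gamma\partial_nP^{-1}$. We first check that Lemma 4 holds with $\mathcal C$ in place of $1_\omega$. For $u$ with spectrum in $\{P\ge1/(2h)\}$, inequality (17) and its standard wave analogue give
$$\int_I\|\mathcal Ce^{-itH}u\|^2dt\le C(|I|+h)\|u\|^2,\qquad H=P^2\text{ or }2P/h .$$
Summing over intervals of length $h$, we see that replacing $1_{[0,T]}$ by $\psi$ costs $O(\varepsilon)+o(1)$ at high frequency. In part (a), compare the two propagators on a window by expanding the exponential of the small operator $P^2-2P/h-\mathrm{const}$ in powers of $t$. In part (b), use unique continuation from Cauchy data on $\Gamma$. The rest of the proof is unchanged.

Next we identify the rays that never meet $\Gamma$. As $\alpha\to0$, any limit of such rays meets $\partial\Omega$ only at vertices of $\gamma$. It cannot use a diagonal of $\gamma$: it would then remain in a meridian plane containing just two vertices, and the diagonal is not normal to the boundary. So the limit is $\gamma$ or its reversal.

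For small $\alpha$, these rays therefore lie in $N_\delta$. By Lemma 8, they are exactly the $\gamma_m$ with $m\in K$, in either orientation.

Now let $T>5\alpha/8$. Choose $\varepsilon>0$ and a rectangle $K''$ with $K\subset\operatorname{int}K''$ and $T_*(\omega_{K''})<T-2\varepsilon$. Every ray starting in $\overline{\omega_{K''}}$ meets $\Gamma$, so (4) applies. Summing (4) over unit intervals gives, for every high-frequency sequence,
$$\int_\varepsilon^{T-\varepsilon}\|e^{-2itP/h}u_h\|^2_{L^2(\omega_{K''})}dt\le C\int_0^T\|\mathcal Ce^{-2itP/h}u_h\|^2dt+O(h^2).$$
The left side is bounded away from zero, by internal observability and Lemma 4(a). The boundary version of Lemma 4 now gives $T_*(\Gamma)\le T$. This proves Theorem 1. ∎

## 8. Closed manifolds: proof of Theorem 2

Use coordinates $x_1,\dots,x_d$ with $x_3\in\mathbb R/2\pi\mathbb Z$. Choose positive numbers $b_4,\dots,b_d$ such that $1,b_4,\dots,b_d$ are rationally independent. Put $b=1+\sum b_k$ and take $0<\varepsilon<1/(4b)$.

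Near the circle $\gamma=\{x_1=\pi/4,\ x_2=x_4=\dots=x_d=0\}$, define a metric by
$$p^2=\xi_3^2+\xi_1^2+(\xi_2+\varepsilon\xi_3\sin x_1)^2+\sum_{k\ge4}\big(\xi_k^2+b_k^2\varepsilon^2\xi_3^2x_k^2\cos^2x_1\big).$$
A neighbourhood of $\gamma$ is a circle times a ball. It embeds in $\mathbb R^d$, hence in $M$. Extend the metric arbitrarily to the rest of $M$.

The function $p-\xi_3$ vanishes to second order on
$$\Sigma=\{\xi_3>0,\ \xi_1=\xi_2+\varepsilon\xi_3\sin x_1=0,\ x_k=\xi_k=0\ (k\ge4)\}.$$
So the $x_3$-circles in $\{x_4=\dots=x_d=0\}$ are geodesics of length $2\pi$. They form a family $\mathcal O$ with coordinates $(x_1,x_2)$ and symplectic form $\pm\varepsilon\cos x_1\,dx_1\wedge dx_2$.

The normal Hessian of $p-\xi_3$ is positive definite, with frequencies $\varepsilon\cos x_1$ and $b_k\varepsilon\cos x_1$. Hence (H1)–(H3) hold, with
$$(\lambda_k)=\frac{(1,b_4,\dots,b_d)}{b},\qquad\theta=2\pi b\,\varepsilon\cos x_1,\qquad X=\pm b\tan x_1\,\partial_{x_2}.$$

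Let $\omega$ be the complement of
$$\{\pi/4\le x_1\le\pi/4+\alpha,\quad 0\le x_2\le\alpha,\quad |x_k|\le\alpha\ (k\ge4)\}.$$
Then $T^-=T^+=\alpha/b$. For small $\alpha$, Theorem 3 gives $T_*(\omega)=\alpha/b$. Multiplying the metric by a constant multiplies $T_*$ by the same constant, so every value $\tau>0$ occurs.

For $d=3$, the metric is
$$dx_1^2+dx_2^2+(dx_3-\varepsilon\sin x_1\,dx_2)^2.$$
It is real-analytic on all of $\mathbb T^3$ and tends to the flat metric as $\varepsilon\to0$. ∎

## References

1. N. Anantharaman, M. Léautaud, F. Macià, *Wigner measures and observability for the Schrödinger equation on the disk*, Invent. Math. 206 (2016).
2. N. Anantharaman, F. Macià, *Semiclassical measures for the Schrödinger equation on the torus*, J. Eur. Math. Soc. 16 (2014).
3. K. Arita, A. Sugita, K. Matsuyanagi, *Semiclassical origin of superdeformed shell structure in the spheroidal cavity model*, Prog. Theor. Phys. 100 (1998).
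4. C. Bardos, G. Lebeau, J. Rauch, *Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary*, SIAM J. Control Optim. 30 (1992). See also their Appendix II in J.-L. Lions, *Contrôlabilité exacte*, Tome 1, Masson, 1988.
5. I. Beschastnyi, U. Boscain, M. Sigalotti, *An obstruction to small-time controllability of the bilinear Schrödinger equation*, arXiv preprint, November 2019.
6. V. Boulard, A. Hayat, E. Trélat, *Minimal time for heat observability on almost-Riemannian surfaces*, arXiv:2610.16568.
7. N. Burq, C. Sun, *Time optimal observability for Grushin Schrödinger equation*, arXiv:1910.03691.
8. N. Burq, H. Zhu, *Resolvent bounds imply observability from measurable time sets for Schrödinger equations*, arXiv:2510.24517.
9. N. Burq, M. Zworski, *Geometric control in the presence of a black box*, J. Amer. Math. Soc. 17 (2004).
10. S. Dyatlov, L. Jin, S. Nonnenmacher, *Control of eigenfunctions on surfaces of variable curvature*, J. Amer. Math. Soc. 35 (2022).
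11. C. Fermanian Kammerer, C. Letrouit, *Observability and controllability for the Schrödinger equation on quotients of groups of Heisenberg type*, arXiv:2009.13877.
12. V. Guillemin, R. Melrose, *The Poisson summation formula for manifolds with boundary*, Adv. Math. 32 (1979).
13. M. Hitrik, J. Sjöstrand, *Non-selfadjoint perturbations of selfadjoint operators in 2 dimensions I*, Ann. Henri Poincaré 5 (2004).
14. G. Lebeau, *Contrôle de l'équation de Schrödinger*, J. Math. Pures Appl. 71 (1992).
15. F. Macià, G. Rivière, *Concentration and non-concentration for the Schrödinger evolution on Zoll manifolds*, Comm. Math. Phys. 345 (2016).
16. L. Miller, *Controllability cost of conservative systems: resolvent condition and transmutation*, J. Funct. Anal. 218 (2005).
17. A. Prouff, *Observability of the Schrödinger equation with subquadratic confining potential in the Euclidean space*, arXiv:2307.00839.
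18. M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
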